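# Decoding Reed–Solomon and algebraic geometry codes over small alphabets is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that maximum-likelihood decoding of Reed–Solomon codes is NP-hard over fields of polynomial size, at every rate and in every characteristic. For length $N$ and dimension $k$, it is NP-complete to decide whether some codeword agrees with a given word in $k+d$ positions, even when $d\ge N^{1-\varepsilon}$ and the field has at most $N^4$ elements. Under randomized reductions, hardness extends to $d=\Omega(N/\log N)$. In large characteristic this order is optimal, unless NP has randomized subexponential algorithms. We also prove Cheng's 2005 conjecture that decoding algebraic geometry codes is NP-hard over a fixed alphabet, and we show that their minimum distance is NP-hard to compute over polynomial-size alphabets.

## 1. Introduction

The decision version of Reed–Solomon decoding is the following problem in NP.

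> **RS decoding.** The input is a field $K$ of size $Q$, a set $D\subseteq K$ of size $N$, integers $k,d$, and a word $y\in K^D$. Is there a polynomial of degree less than $k$ that agrees with $y$ at $k+d$ or more points?

The *gap* $d$ is the amount by which the decoding radius lies below the covering radius $N-k$. A maximum-likelihood decoder solves the problem for every $d$.

### Previous results

The known NP-hardness results all use superpolynomial alphabets.

| Source | Gap $d$ | Field size $Q$ |
|---|---|---|
| Guruswami–Vardy [GV] | $1$ | $2^{N^{\Omega(1)}}$ |
| Gandikota–Ghazi–Grigorescu [GGG] | $c\log N/\log\log N$ | $2^{\mathrm{poly}(N)}$ |
| Wan–Zhang [WZ] | $N^\alpha$, any $\alpha<1/2$ | $2^{\Theta(N^\eta\log N)}$, $\eta>0$ |
| **Theorem 1(a)** | $N^{1-\varepsilon}$ | $\le N^4$ |
| **Theorem 1(b)**, randomized | $cN/\log N$ | $\le N^{12}$ |

Wan and Zhang leave polynomial-size alphabets open. To our knowledge, NP-hardness over such alphabets was not known at any radius. Cheng and Wan [CW1, CW2] gave reductions from discrete logarithms in that setting.

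On the algorithmic side, Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] recently showed that constant rate and gap $d=\Omega(N)$ allow decoding in time $Q^{O(1)}$ in large characteristic. See also [J, HKS].

For algebraic geometry (AG) codes, Cheng [C] proved that decoding and minimum distance are NP-hard. His reductions are randomized and use elliptic curves over exponentially large fields. He conjectured that decoding remains NP-hard for a family of AG codes with a fixed alphabet.

### New results

Fix a rational rate $R\in(0,1)$ and a prime $p$.

**Theorem 1.** *Consider RS decoding with $k=\lfloor RN\rfloor$.*

*(a) For every $\varepsilon>0$, it is NP-complete under deterministic many-one reductions on instances of characteristic $p$ with $Q\le N^4$ and $d\ge N^{1-\varepsilon}$.*

*(b) For some $c=c(R)>0$, it is NP-hard under randomized reductions on instances with $Q\le N^{12}$ and $d\ge cN/\ln N$. This holds in characteristic $p$, and also in characteristic greater than $N$. The reduction never errs on NO instances.*

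**Theorem 2.** *On instances with characteristic greater than $N$, $Q=N^{O(1)}$, $k=\lfloor RN\rfloor$ and $d=\omega(N/\log N)$, RS decoding can be solved in time $\exp(N^{o(1)})$.*

Theorem 2 uses the algorithm of [BCPZZ]; we only analyze its parameters for a shrinking relative gap. Together, the two theorems show that $N/\log N$ is the exact order of the largest NP-hard gap over polynomial-size fields of large characteristic, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(\exp(n^{o(1)}))$.

Given a curve of genus $g$, a set $D$ of $N$ rational points, and a divisor $G$ disjoint from $D$, the AG code $C(D,G)$ consists of the evaluations of $L(G)$ on $D$. Its designed distance is $N-\deg G$.

**Theorem 3.** *For every $\varepsilon>0$, deciding whether the minimum distance of an AG code equals its designed distance is NP-hard under deterministic reductions. This holds for codes of dimension $\lfloor RN\rfloor$ on Fermat curves of genus at most $N^\varepsilon$, over fields of characteristic $p$ and size at most $N^4$.*

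Elliptic curves could not give Theorem 3 unless P = NP. Over polynomial-size fields, their minimum distance problem is solved by dynamic programming in the group of points.

**Theorem 4 (Cheng's conjecture).** *Fix a sufficiently large prime power $s$. There is a polynomial-time constructible, asymptotically good sequence of AG codes over $\mathbb F_{s^8}$, with*
$$\dim C(D,G)=\deg G+1-g=\frac{10N}{s^2(s-14)},\qquad g\le\deg G\le\frac{11N}{s-14},$$
*for which maximum-likelihood decoding is NP-hard under deterministic reductions. It is even NP-hard to distinguish words whose best agreement with the code is $N/s^2$ from words whose best agreement is $O(N/s^3)$. The implied constant is absolute.*

We do not obtain Theorem 1 for prime fields or full-length codes, or Theorem 3 for a fixed alphabet. The codes of Theorem 4 have small constant rate and repeated coordinates, and we do not claim that they beat the Gilbert–Varshamov bound.

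### The method

As in [CW1, GGG], we view decoding as choosing a subset of $D$ with $d$ prescribed elementary symmetric functions. A few points of $D$ encode a hard instance. The others are *fillers*, which complete a valid solution by Weil's bound. Such completions, including the use of a subfield, go back to [CW1, CW2]. The idea of fillers that vanish in a quotient is from [WZ].

The reduction in [WZ] stores the instance in the first moment. That is a single field element, so the field must be large. We instead store the instance in a group ring.

Our fillers lie on three lines $\theta\mathbb F_q$ in $\mathbb F_{q^4}$. A $4\times4$ determinant over $\mathbb Z[\mathbb F_{q^4}^*]$ annihilates all of them. What remains has so few terms that the $d$ conditions force an exact identity in the group ring. This identity says that the chosen points are tiled by three kinds of twisted Galois orbits, and that tiling problem is NP-hard.

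## 2. A tiling problem certified by a determinant

Take variables $x_1,x_2,x_3,y_1,y_2,y_3$, and put $x_0=y_0=1$. A *cell* is a pair $(s,m)$, where $s\in\{0,1,2,3\}$ and $m$ is a monomial. There are three types of *tile*, each with four cells:
$$A(m)=\{(s,m)\}_s,\qquad B(m)=\{(s,mx_s)\}_s,\qquad C(m)=\{(s,my_s)\}_s .$$
For a finite set $Z$ of cells, define the integer polynomials $z_s=\sum_{(s,m)\in Z}m$ and
$$\det Z=\det\begin{pmatrix}1&1&1&1\\1&x_1&x_2&x_3\\1&y_1&y_2&y_3\\z_0&z_1&z_2&z_3\end{pmatrix}.$$

We reduce from the NP-complete problem EXACT COVER: given $S_1,\dots,S_I\subseteq[J]$, does some subfamily partition $[J]$? By repeating a set, we may assume that $I$ exceeds any given constant.

**Lemma 5.** *From an EXACT COVER instance one can construct, in polynomial time, sets of cells $M\subseteq P$ with the following properties. Here $n=|P|\ge I$, and all monomials in $P$ have degree at most $n$.*

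1. *For a YES instance, some $Z$ with $M\subseteq Z\subseteq P$ is a disjoint union of tiles.*
2. *If $M\subseteq Z\subseteq P$ and $\det Z=0$, then the instance is YES.*

*Proof.* Write $\langle h,j,i\rangle=x_1^hx_2^jy_1^i$. For $i\in[I]$ and $j\in[J]$, call the following tiles *allowed*:

- $A\langle0,j,i\rangle$ and $B\langle0,j,i\rangle$, always;
- $A\langle1,j,i\rangle$ and $B\langle1,j,i\rangle$, if $j\in S_i$;
- $A\langle2,j,i\rangle$ and $C\langle2,j,i\rangle$, if $i<I$.

Let $P$ be their union. Then $n\ge4IJ\ge I+J+3$, which gives the degree bound.

Given a selection of allowed tiles, let $a(m),b(m),c(m)\in\{0,1\}$ indicate whether $A(m),B(m),C(m)$ are selected. Tiles that are not allowed have indicator $0$. The cell $(s,m)$ is covered $a(m)+b(m/x_s)+c(m/y_s)$ times.

Let $M$ consist of the cells in the following table; all lie in $P$. Each equation says that its cell is covered exactly once.

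| Cell | Equation |
|---|---|
| $(0,m)$, with $A(m)$ allowed | $a(m)+b(m)+c(m)=1$ |
| $(2,\langle0,j,i\rangle)$, $j\ge2$ | $a\langle0,j,i\rangle+b\langle0,j-1,i\rangle=1$ |
| $(1,\langle1,j,i\rangle)$, $j\in S_i$ | $a\langle1,j,i\rangle+b\langle0,j,i\rangle=1$ |
| $(1,\langle2,j,i\rangle)$, all $j,i$ | $a\langle2,j,i\rangle+b\langle1,j,i\rangle+c\langle2,j,i-1\rangle=1$ |

The first row determines $a$ from $b$ and $c$. The next two rows then say that all allowed $B$-tiles with last index $i$ have a common indicator $\xi_i$. Put $c_{j,0}=0$, $c_{j,I}=1$, and $c_{j,i}=c\langle2,j,i\rangle$ for $0<i<I$. The last row becomes
$$c_{j,i}=c_{j,i-1}+\xi_i\,\mathbf 1[j\in S_i].$$
So the system has a $0/1$ solution exactly when an exact cover exists.

For (1), take such a solution. The only cells outside $M$ that lie in two allowed tiles are the cells $(2,\langle1,j,i\rangle)$ with $j-1,j\in S_i$. Each is covered $(1-\xi_i)+\xi_i=1$ times. Thus the selected tiles are disjoint, and we let $Z$ be their union.

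For (2), note that distinct allowed tiles have distinct cells with $s=3$. Select the tiles for which that cell lies in $Z$. Then
$$z_3=u_A+x_3u_B+y_3u_C,$$
where $u_\tau$ is the sum of the monomials indexing the selected tiles of type $\tau$.

The polynomials $u_\tau,z_0,z_1,z_2$ lie in $\mathcal F=\mathbb Q(x_1,x_2,y_1,y_2)$. The upper-left $3\times3$ block of the matrix is invertible over $\mathcal F$. Hence there are $v_A,v_B,v_C\in\mathcal F$ with
$$z_s=v_A+x_sv_B+y_sv_C\qquad(s=0,1,2).$$
Since $\det Z=0$, this also holds for $s=3$. The elements $1,x_3,y_3$ are linearly independent over $\mathcal F$, so $v_\tau=u_\tau$.

The indicator of $Z$ is therefore the sum of the indicators of the selected tiles. Every cell of $M$ is covered exactly once, so an exact cover exists. ∎

In Sections 3, 4 and 6 we fix $M,P,n$ as above and assume that $n$ is sufficiently large.

## 3. Two tools

### Tiles as Galois orbits

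Let $r>(2n+3)^3$ be a prime power. Put $K_0=\mathbb F_{r^4}$ and $\sigma(a)=a^r$. Write $[a]$ for the basis elements of the group ring $\mathbb Z[K_0^*]$. We identify a set with the sum of its basis elements, and write $\|z\|$ for the sum of the absolute values of the coefficients of $z$.

Given $\theta_A=1$ and $\theta_B,\theta_C\in K_0^*$, let $\Delta(z)$ be the determinant with rows
$$([\sigma^s\theta_A])_s,\quad([\sigma^s\theta_B])_s,\quad([\sigma^s\theta_C])_s,\quad(\sigma^sz)_s\qquad(0\le s\le3).$$
Let $c_s\in\mathbb Z[K_0^*]$ be the cofactors of the last row. Then
$$\Delta(z)=\sum_{s=0}^3c_s\,\sigma^sz,\qquad \|\Delta(z)\|\le24\|z\|,\qquad \sum_{s=0}^3c_s[\sigma^s\theta_\tau]=0\quad(\tau=A,B,C).\tag{1}$$

**Lemma 6.** *In time $\mathrm{poly}(r)$ one can find $\theta_B,\theta_C$ and an injection $\iota:P\to K_0^*$ such that:*

1. *the four sets $\iota P$, $\theta_A\mathbb F_r^*$, $\theta_B\mathbb F_r^*$, $\theta_C\mathbb F_r^*$ are pairwise disjoint;*
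2. *$\iota$ maps each tile of type $\tau$ in $P$ to $\theta_\tau$ times a $\sigma$-orbit;*
3. *if $Z\subseteq P$ and $\Delta(\iota Z)=0$, then $\det Z=0$.*

*Proof.* Let $\Lambda$ be the free multiplicative abelian group on $b_s,X_s,Y_s$ for $s\in\mathbb Z/4$. Let $\sigma$ act on $\Lambda$ by increasing indices by one. Call an element *small* if all its exponents have absolute value at most $n+1$.

Put $\beta=2n+3$, and find a generator $\gamma$ of $K_0^*$ by exhaustive search. Define a $\sigma$-equivariant homomorphism $\phi:\Lambda\to K_0^*$ by
$$\phi(b_s)=\gamma^{r^s},\qquad\phi(X_s)=\gamma^{\beta r^s},\qquad\phi(Y_s)=\gamma^{\beta^2r^s}.$$
This map is injective on small elements. Indeed, a collision gives
$$\sum_{s=0}^3(e_{s0}+e_{s1}\beta+e_{s2}\beta^2)r^s\equiv0\pmod{r^4-1},\qquad |e_{si}|<\beta .$$
Each parenthesis has absolute value at most $\beta^3-1<r-1$, so the sum is zero as an integer. Considering the lowest nonzero digit, first in base $r$ and then in base $\beta$, shows that all $e_{si}$ vanish.

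Identify $x_s=X_s/X_0$ and $y_s=Y_s/Y_0$. Set
$$\theta_B=\phi(X_0),\qquad\theta_C=\phi(Y_0),\qquad\iota(s,m)=\phi\big(\sigma^{-s}(b_0m)\big).$$
The elements $\sigma^{-s}(b_0m)$, for $(s,m)\in P$, are distinct and have exponents of absolute value at most $n$. So $\iota$ is injective.

For (1), let $v\in\{1,X_0,Y_0\}$, and let $u\ne v$ be one of these three elements or an element $\sigma^{-s}(b_0m)$. If $\phi(u/v)\in\mathbb F_r$, then the small elements $u\,\sigma v$ and $v\,\sigma u$ have the same image. This would make $u/v$ invariant under $\sigma$ in $\Lambda$, which it is not.

For (2), use $\sigma^{-s}(b_0mx_s)=X_0\cdot\sigma^{-s}(b_0m/X_0)$ for type $B$. The other types are the same.

For (3), form the determinant $\Delta(\iota Z)$ in $\mathbb Z[\Lambda]$, before applying $\phi$. All its monomials are small, so it vanishes there too. Each monomial contains exactly one of the $b_s$. The part containing $b_0$ is $b_0X_0Y_0\det Z$. ∎

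### Completion by fillers

**Lemma 7.** *Let $u_1,\dots,u_\nu$ lie in a finite abelian group $U$, and suppose $|\sum_i\chi(u_i)|\le\nu/2$ for every nontrivial character $\chi$. Let $0<w<\nu$ and $\lambda=w/\nu$. If*
$$\lambda(1-\lambda)\nu/2\ge\ln\big((\nu+1)|U|\big),$$
*then every element of $U$ is a product of exactly $w$ of the $u_i$, with distinct indices.*

*Proof.* Let $a_\chi$ be the coefficient of $\zeta^w$ in $\prod_i(1-\lambda+\lambda\zeta\chi(u_i))$. By orthogonality, the number of representations of $u\in U$ is a positive constant times $\sum_\chi\overline{\chi(u)}a_\chi$.

For the trivial character, $a_\chi$ is the largest term of a binomial distribution. So it is at least $1/(\nu+1)$.

For $|\omega|=1$ we have $|1-\lambda+\lambda\omega|^2=1-2\lambda(1-\lambda)(1-\operatorname{Re}\omega)$. For nontrivial $\chi$, the product therefore has modulus at most $\exp(-\lambda(1-\lambda)\nu/2)$ on $|\zeta|=1$. Cauchy's estimate gives $|a_\chi|\le1/((\nu+1)|U|)$. Hence the trivial character outweighs all the others together. ∎

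We use two standard consequences of Weil's theorem [Ro, Chapters 4, 5 and 9].

**(W1)** For a nontrivial character $\chi$ of the multiplicative group $1+T\mathbb F_r[T]$ modulo $T^{\delta+1}$,
$$\Big|\sum_{v\in\mathbb F_r^*}\chi(1-vT)\Big|\le\delta\sqrt r.$$

**(W2)** Let $X/\mathbb F_q$ have genus $g\ge1$ and a rational point $O$. Then $|\#X(\mathbb F_q)-q-1|\le2g\sqrt q$. The group $\mathrm{Pic}^0(X/\mathbb F_q)$ has order at most $(\sqrt q+1)^{2g}$, and each of its nontrivial characters satisfies
$$\Big|\sum_{v\in X(\mathbb F_q)}\chi(v-O)\Big|\le(2g-2)\sqrt q.$$

## 4. Reed–Solomon codes: proof of Theorem 1

### The instance

Let $e\equiv1\pmod4$ be a positive integer coprime to $r-1$. Put $q=r^e$ and $K=\mathbb F_{q^4}$. The map $a\mapsto a^q$ extends $\sigma$ from $K_0$ to $K$. Thus (1) defines $\Delta$ on $\mathbb Z[K^*]$, with the same norm bound, and gives
$$\Delta([a])=0\qquad\text{for all }a\in\theta_\tau\mathbb F_q^*.\tag{2}$$

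Let $\mu\subseteq\mathbb F_q^*$ be the subgroup of order $L=(q-1)/(r-1)$. We have $K_0\cap\mathbb F_q=\mathbb F_r$ and $\gcd(L,r-1)=\gcd(e,r-1)=1$. Hence $\mu\cap K_0^*=\{1\}$.

For a set $H\subseteq\mathbb F_r^*$, chosen later, define
$$D=\mu\cdot\big(\iota(P\setminus M)\cup\theta_AH\cup\theta_BH\cup\theta_CH\big),\qquad N=|D|=L\big(|P\setminus M|+3|H|\big),$$
$$\delta=24n,\qquad k=\lfloor RN\rfloor,\qquad t=L\big(\lceil k/L\rceil+\delta\big),\qquad d=t-k.$$
Then
$$\delta L\le d<(\delta+1)L.\tag{3}$$

For $z=\sum z_a[a]\in\mathbb Z[K^*]$, put $\Pi_z(T)=\prod_a(1-aT)^{z_a}\in K[[T]]$. Write $\Pi_{\mu\cdot\iota M}(T)^{-1}=\sum_j\omega_jT^j$. The received word is the evaluation on $D$ of the monic polynomial
$$y(X)=\sum_{j=0}^d\omega_jX^{t-j}.$$

A polynomial $f$ of degree less than $k$ has $t$ agreements with $y$ exactly when $y-f=\prod_{a\in V}(X-a)$ for some $t$-element set $V\subseteq D$. Comparing the top $d+1$ coefficients, the decoding instance is YES exactly when some such $V$ satisfies
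$$V+\mu\cdot\iota M\in\mathcal I,\qquad\text{where }\mathcal I=\{z:\Pi_z\equiv1\bmod T^{d+1}\}.\tag{4}$$

### Soundness

The set $\mathcal I$ has two properties.

- **It is a $\sigma$-stable ideal**, so $\Delta(\mathcal I)\subseteq\mathcal I$. Indeed, $\Pi_{z+z'}=\Pi_z\Pi_{z'}$ and $\Pi_{[a]z}(T)=\Pi_z(aT)$, while $\Pi_{\sigma z}$ is obtained by applying $\sigma$ to the coefficients of $\Pi_z$.
- **It contains no nonzero $z$ with $\|z\|\le d$.** The positive and negative parts of such a $z$ give polynomials of degree at most $d$ that are congruent modulo $T^{d+1}$. They are equal, so $z=0$.

Suppose (4) holds. Remove from $V+\mu\cdot\iota M$ the fillers, meaning the points of the three sets $\mu\theta_\tau H$. What remains has the form
$$z'=\sum_{\zeta\in\mu}[\zeta]\,\iota Z_\zeta,\qquad M\subseteq Z_\zeta\subseteq P.$$
By (2), $\Delta(z')=\Delta(V+\mu\cdot\iota M)\in\mathcal I$. By (1) and (3), $\|\Delta(z')\|\le24nL\le d$. Therefore
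$$0=\Delta(z')=\sum_{\zeta\in\mu}[\zeta]\,\Delta(\iota Z_\zeta).$$
The summands are supported on different cosets of $K_0^*$, so $\Delta(\iota Z_1)=0$. By Lemmas 6(3) and 5(2), an exact cover exists. This argument works for every $H$.

### Completeness

Let $U$ be the group $1+T\mathbb F_r[T]$ modulo $T^{\delta+1}$; it has order $r^\delta$. We will choose $H$ with $|H|/n\to\infty$ and with the following property.

> $(*)$ For each integer $w$ with $R/2\le w/|H|\le(1+R)/2$, every element of $U$ equals $\prod_{v\in V'}(1-v^LT)$ for some $V'\subseteq H$ of size $w$.

Suppose an exact cover exists, and take $Z$ from Lemma 5(1). By Lemma 6(2), $\iota Z$ is a disjoint union $\bigsqcup_\tau\theta_\tau W_\tau$, where each $W_\tau\subseteq K_0^*$ is $\sigma$-stable. Thus $\prod_{v\in W_\tau}(1-v^LT)$ has coefficients in $\mathbb F_r$.

Split $t/L-|Z\setminus M|$ into three integers $w_\tau$, as equally as possible. Each is $R|H|+O(n)$. By $(*)$, there are sets $V_\tau\subseteq H$ of size $w_\tau$ with
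$$\prod_{v\in W_\tau}(1-v^LT)\prod_{v\in V_\tau}(1-v^LT)\equiv1\pmod{T^{\delta+1}}.$$
Substitute $(\theta_\tau T)^L$ for $T$, and use $\prod_{\zeta\in\mu}(1-\zeta aT)=1-a^LT^L$. By (3), this shows that $\mu\theta_\tau W_\tau+\mu\theta_\tau V_\tau\in\mathcal I$. Summing over $\tau$, the set
$$V=\mu\cdot\Big(\iota(Z\setminus M)\cup\bigcup_\tau\theta_\tau V_\tau\Big)$$
satisfies (4). It has exactly $t$ elements.

### Parameters for (a)

Fix a prime $e\equiv1\pmod4$ with $e>\max(p,1/\varepsilon)$. Since $e\nmid p-1$, it cannot divide both $p^j-1$ and $p^{j+1}-1$. So there is a power $r$ of $p$ with
$$(2n+3)^3<r\le p^2(2n+3)^3,\qquad\gcd(e,r-1)=1.$$

Take $H=\mathbb F_r^*$, which is permuted by $v\mapsto v^L$. Both $\delta\sqrt r$ and $\ln|U|$ are $o(r)$. So (W1) and Lemma 7 give $(*)$.

We have $q\le N\le4q$. Hence $Q=q^4\le N^4$ and $d\ge24L\ge24q^{1-1/e}\ge N^{1-\varepsilon}$. Since $Q=n^{O(1)}$, the whole construction takes deterministic polynomial time.

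### Parameters for (b)

Take $e=1$, so $L=1$ and $d=24n$. Let $r$ be either the least power of $p$ or the least prime exceeding $(2n+3)^3$. Then $\ln|U|\le100\,n\ln n$.

Draw $\nu=\lceil Cn\ln n\rceil$ independent uniform elements $v_i\in\mathbb F_r^*$, where $C=C(R)$ is a large constant. They are distinct with probability $1-o(1)$. If they are distinct, let $H$ be their set. Otherwise let $H$ be any $\nu$-element subset of $\mathbb F_r^*$.

We argue as Alon and Roichman do in [AR]. For nontrivial $\chi$, (W1) shows that $\chi(1-v_iT)$ has expectation of modulus at most $1/4$. Hoeffding's inequality, applied to the real and imaginary parts, gives
$$\Pr\Big[\Big|\sum_i\chi(1-v_iT)\Big|>\nu/2\Big]\le4\exp(-\nu/128).$$
For large $C$, a union bound over $\chi$ and Lemma 7 give $(*)$ with probability $1-o(1)$.

Finally, $N\sim3Cn\ln n$. Thus $d\sim(8/C)N/\ln N$ and $Q=r^4\le N^{12}$. When $r$ is prime, the characteristic exceeds $N$. ∎

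## 5. The gap is optimal: proof of Theorem 2

We use the interpolation of [BCPZZ], as presented in [HKS]. Write $f^{(i)}$ for the $i$th Hasse derivative. We need the following theorem of Kopparty [K], in the form stated in [HKS].

> Let $\Psi\in\mathbb F_Q[X,Y_0,\dots,Y_h]$ be nonzero. Suppose the characteristic exceeds $k$ and every $\deg_{Y_i}\Psi$. Then all $f$ of degree less than $k$ with $\Psi(X,f,f^{(1)},\dots,f^{(h)})=0$ can be listed in time $Q^{O(h)}$ times a polynomial in $k$ and in the size and degree of $\Psi$.

We may assume $t=k+d\le N$. Put
$$h=\lceil\exp(6N/d)\rceil=N^{o(1)},\qquad m=h^3,\qquad\eta=\sum_{i=1}^h\frac1i,\qquad\lambda=\frac\eta m\le h^{-2},\qquad W=\frac h\lambda .$$
We seek a nonzero $\Psi$ spanned by the monomials $X^aY_0^{b_0}\cdots Y_h^{b_h}$ with
$$a+k\sum_{i\ge0}b_i<mt,\qquad\sum_{i\ge1}ib_i\le W.$$
For each $\alpha\in D$, substitute
$$X=\alpha+T,\qquad Y_0=y_\alpha-\sum_{i=1}^h(-T)^iY_i+E.$$
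Require the coefficient of $T^aE^jY_1^{c_1}\cdots Y_h^{c_h}$ to vanish whenever $a+(h+1)j<m$.

Taylor's formula gives $f(\alpha)=\sum_{i\ge0}(-T)^if^{(i)}(\alpha+T)$. So if $f(\alpha)=y_\alpha$, the substitution holds with $Y_i=f^{(i)}(\alpha+T)$ and with $E$ divisible by $T^{h+1}$. Hence $\Psi(X,f,\dots,f^{(h)})$ vanishes to order at least $m$ at $\alpha$. Its degree is less than $mt$, so it is zero whenever $f$ has $t$ agreements.

It remains to show that there are more unknowns than conditions. Let $V$ be the volume of the simplex $\mathcal S=\{x\in\mathbb R_{\ge0}^h:\sum ix_i\le W\}$.

**Unknowns.** Given $b_1,\dots,b_h$, there are at least $(mt-k\sum_{i\ge1}b_i)_+^2/(2k)$ choices of $(a,b_0)$. The mean of $\sum x_i$ on $\mathcal S$ is $W\eta/(h+1)\le m$. By rounding coordinates down and applying Jensen's inequality, the number of unknowns is at least
$$\int_{\mathcal S}\frac{(mt-k\sum x_i)_+^2}{2k}\,dx\ \ge\ \frac{Vm^2d^2}{2k}.$$

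**Conditions.** Each $Y_i$ introduced by the substitution comes with a factor $T^i$. So a monomial of $T$-degree $a$ has $\sum ic_i\le W+a$. Comparing unit cubes with a larger simplex, the number of such vectors $c$ is at most
$$V\big(1+(a+h^2)/W\big)^h\le V\mathrm e^{1+\lambda a}.$$
Put $u=m-a$; there are at most $1+u/h$ choices of $j$. Since $\mathrm e^\eta\le\mathrm eh$, the number of conditions at one point is at most
$$V\mathrm e^{1+\eta}\sum_{u\ge1}\Big(1+\frac uh\Big)\mathrm e^{-\lambda u}\le\mathrm e^2V\Big(\frac h\lambda+\frac1{\lambda^2}\Big)<\frac{15Vm^2}{\eta^2}.$$

Since $\eta\ge\ln h\ge6N/d$, the total is less than $15Vm^2d^2/(36N)$. This is less than the number of unknowns, so $\Psi$ exists.

Linear algebra finds $\Psi$ in time $h^{O(h)}N^{O(1)}$. Its degrees in the $Y_i$ are $O(h^3)<N$. Kopparty's algorithm then lists all candidates in time $\exp(N^{o(1)})$, and we check each one. ∎

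## 6. Minimum distance: proof of Theorem 3

Let $r$ be the least power of $p$ exceeding $(2n+3)^3$, and apply Lemma 6. Fix $e\equiv1\pmod4$ with $e\ge\max(17,8/\varepsilon)$. Put $q=r^e$ and $K=\mathbb F_{q^4}$, and extend $\sigma$ to $K$ as before.

**The curve.** Let $\ell=r^4-1$, and let $X$ be the smooth projective plane curve $x^\ell+y^\ell=1$. Its genus is $g=(\ell-1)(\ell-2)/2<r^8$. As on any smooth plane curve of degree $\ell$, every nonconstant function has degree at least $\ell-1$.

The group $K_0^*$ acts on $X$ by $a\cdot(x,y)=(ax,y)$. This action is compatible with $\sigma$ and fixes $O=(0,1)$. Thus (1) defines $\Delta$ on divisors supported on $X(K)$, and $\Delta$ preserves principal divisors. By the last identity in (1), $\Delta$ annihilates $\theta_\tau v$ for every $v\in X(\mathbb F_q)$. In particular, it annihilates $O$.

**The code.** Let $H$ be the set of affine points of $X(\mathbb F_q)$ with $x\ne0$. It omits at most $2\ell$ rational points, so $|H|\sim q$ by (W2). Fix $v_0\in H$; its stabilizer in $K_0^*$ is trivial. Put
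$$D=\iota(P\setminus M)v_0\cup\theta_AH\cup\theta_BH\cup\theta_CH,\qquad N=|D|,$$
$$t=\lfloor RN\rfloor+g-1,\qquad G=(t+|M|)O-(\iota M)v_0 .$$

The sets $(\iota P)v_0$ and $\theta_\tau H$ are pairwise disjoint, by Lemma 6(1) and $K_0\cap\mathbb F_q=\mathbb F_r$. So $D$ avoids the support of $G$, and $N\sim3q$. This gives $|K|\le N^4$ and $g\le N^\varepsilon$. Since $2g-2<t=\deg G<N$, the code has dimension $\lfloor RN\rfloor$.

A generator matrix is computable in polynomial time. The functions $x/(y-1)$ and $1/(y-1)$ have poles only at $O$, of orders $\ell-1$ and $\ell$. These orders generate a semigroup with exactly $g$ gaps, so monomials in the two functions give a basis of every $L(jO)$. Imposing vanishing at $(\iota M)v_0$ gives $L(G)$.

As in [C], the minimum distance equals $N-t$ exactly when some $t$-element set $V\subseteq D$ is linearly equivalent to $G$.

**Soundness.** Suppose $V-G$ is principal. Let $Z$ consist of $M$ and the cells whose points lie in $V$. Then $\Delta(V-G)=\Delta(\iota Z)v_0$ is principal and has norm at most $24n<\ell-1$. It must therefore be zero. Hence $\Delta(\iota Z)=0$, and Lemmas 6(3) and 5(2) give an exact cover.

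**Completeness.** Given an exact cover, write $\iota Z=\bigsqcup_\tau\theta_\tau W_\tau$ as in Section 4. Each divisor $W_\tau v_0$ is defined over $\mathbb F_q$. Split $t-|Z\setminus M|$ into three nearly equal integers $w_\tau$, so that $w_\tau/|H|\to R$.

Apply Lemma 7 to the classes of $v-O$, for $v\in H$, in $\mathrm{Pic}^0(X/\mathbb F_q)$. By (W2), the character sums are at most $2g\sqrt q+2\ell=o(q)$. The logarithm of the group order is also $o(q)$. We obtain sets $V_\tau\subseteq H$ of size $w_\tau$ with
$$V_\tau+W_\tau v_0\sim(w_\tau+|W_\tau|)O.$$
Apply $\theta_\tau$ and sum over $\tau$. The set $V=\iota(Z\setminus M)v_0\cup\bigcup_\tau\theta_\tau V_\tau$ has size $t$ and is linearly equivalent to $G$. ∎

## 7. A fixed alphabet: proof of Theorem 4

This section is independent of the previous ones and has its own notation. We first express an NP-hard problem as polynomial conditions on one function on a curve. The Boolean choices are local choices among roots, as in Manders and Adleman [MA]. A covering curve then lets the received word offer every possible value of that function at each point. All implied constants in degree bounds are absolute.

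### The base curve

Put $F=\mathbb F_{s^2}$ and $K=\mathbb F_{s^8}$. Let $Y/F$ be level $j$ of the Garcia–Stichtenoth tower
$$x_{i+1}^s+x_{i+1}=\frac{x_i^s}{x_i^{s-1}+1}.$$
By [GS], its genus $g_Y$ is at most $\gamma:=s^j$, and $x_1$ has degree $\gamma/s$. The $s^2-s$ fibres $x_1=c$ with $c\in F$ and $c^s+c\ne0$ split completely.

We use the standard algorithms for places, local expansions and Riemann–Roch spaces [He]; see also [SAKSD] for this tower. Over a fixed finite field they run in deterministic polynomial time.

Partition the split fibres into four sets of points, with
$$|W|=10\gamma,\qquad|\mathcal P_1|=2\gamma,\qquad|\mathcal P_2|=\gamma,\qquad|D_0|=(s-14)\gamma.$$
We also regard $W$ as a reduced divisor. Let $K_Y$ be a canonical divisor.

We construct a divisor $A$ supported on $\mathcal P_1$ with
$$\deg A=g_Y-1,\qquad L(A)=0.$$
Start with minus one point. While $\deg A\le g_Y-2$ and $L(A)=0$, the system $|K_Y-A|$ is nonempty and has at most $2g_Y-1$ base points. Add to $A$ a point of $\mathcal P_1$ that is not a base point. By Riemann–Roch, this preserves $L(A)=0$.

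Put $G_0=W+A$. Then $\dim L(G_0)=10\gamma$.

### The code

Let $u=\sum_c1/(x_1-c)$, summed over the fibres making up $W$. Its pole divisor is $W$. Define a cover $\pi:X\to Y$ over $K$ by
$$y^{s^2}+y=u.$$
By Artin–Schreier theory [St, Proposition 3.7.10], $X$ is geometrically irreducible and $\pi$ has degree $s^2$. The cover is totally ramified over $W$, with different exponent $2(s^2-1)$, and is unramified elsewhere. The genus $g$ of $X$ therefore satisfies
$$g-1=s^2(g_Y-1)+10\gamma(s^2-1).$$
The map $y\mapsto y^{s^2}+y$ is the trace from $\mathbb F_{s^4}$ onto $F$. So every point of $D_0$ splits completely over $K$.

Take $D=\pi^{-1}(D_0)$ and $G=\pi^*G_0$. We claim that
$$L(G)=L(G_0)\otimes_FK.\tag{5}$$
Write an element of $L(G)$ as $\sum_{i<s^2}f_iy^i$, with $f_i\in K(Y)$.

- At a place $P\notin W$, the powers of $y$ form an integral basis, since the defining polynomial has derivative $1$. Thus $v_P(f_i)\ge-v_P(A)$ for all $i$.
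- Above a point $P\in W$, the nonzero terms have distinct valuations $s^2v_P(f_i)-i$. Thus $v_P(f_0)\ge-1$, and $v_P(f_i)\ge0$ for $i\ge1$.

So $f_i\in L(A)\otimes K=0$ for $i\ge1$, and $f_0\in L(G_0)\otimes K$. This proves (5).

We now have $N=s^2(s-14)\gamma$ and $\deg G<11s^2\gamma$. The dimension is $10\gamma=\deg G+1-g$. These are the parameters stated in Theorem 4, and the code depends only on $j$.

### Encoding an NP-hard problem

Let $\Sigma=\{0,1\}$ if $s$ is odd, and $\Sigma=\mathbb F_4^*$ if $s$ is even. The following problem is NP-hard.

> Given $w_1,\dots,w_b,w\in F^a$, is $w=\sum_i\xi_iw_i$ for some $\xi\in\Sigma^b$?

In odd characteristic, equations $\xi_1+\xi_2+\xi_3=1$ express positive 1-in-3 SAT. In characteristic two, equations $\xi_v+\xi_{v'}+\xi_{vv'}=0$, one for each edge $vv'$, express graph 3-colouring. We may assume that every $w_i$ is nonzero and that $w$ lies in their $F$-span.

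Take the least level $j\ge2$ with $\gamma\ge5a^2b$. Fix $O\in\mathcal P_2$ and a local parameter there. For $f$ regular at $O$, let $J(f)\in F^a$ be its first $a$ Taylor coefficients.

**Lemma 8.** *For at least $b$ points $P\in\mathcal P_2\setminus\{O\}$, the map $J:L(A+3a^2P)\to F^a$ is onto.*

*Proof.* Put $B=K_Y-A+aO$. Riemann–Roch gives $\dim L(B-iO)=a-i$ for $0\le i\le a$. So the sections of $B$ have vanishing orders $0,\dots,a-1$ at $O$.

Consider the Wronskian of a basis of $L(B)$, formed with Hasse derivatives of orders $0,\dots,a-1$ [SV, §1]. It is nonzero at $O$, and it is a section of a line bundle of degree
$$a\deg B+\binom a2(2g_Y-2)=a^2g_Y.$$
At a point with vanishing orders $j_0<\dots<j_{a-1}$, it vanishes to order at least $\sum_i(j_i-i)$.

If $L(B-3a^2P)\ne0$, that order exceeds $2a^2$. This can happen at no more than $g_Y/2$ points. At the other points, $A+3a^2P-aO$ is nonspecial, so $J$ is onto. At least $\gamma/2-1\ge b$ of these lie in $\mathcal P_2\setminus\{O\}$. ∎

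Find such points $P_1,\dots,P_b$ by testing, and choose $\alpha_i\in L(A+3a^2P_i)$ with $J(\alpha_i)=w_i$. Since $\alpha_i\ne0$ and $L(A)=0$, the function $\alpha_i$ has a pole at $P_i$, of some order $e_i\ge1$.

Put $E=\sum e_iP_i$, so $\deg E\le\gamma$. Let $\alpha=\sum\alpha_i$, and let $\beta$ be an $F$-linear combination of the $\alpha_i$ with $J(\beta)=w$. Define
$$\Phi(T)=\prod_{c\in\Sigma}(T-c\alpha),\qquad H_1=A+E-aO,\qquad H_2=|\Sigma|A+(|\Sigma|-1)E.$$

**Lemma 9.** *The instance is YES if and only if some $f\in F(Y)$ satisfies $f-\beta\in L(H_1)$ and $\Phi(f)\in L(H_2)$.*

*Proof.* Given a solution $\xi$, take $f=\sum\xi_i\alpha_i$. Then $f-\beta\in L(A+E)$ and $J(f-\beta)=0$. Every factor of $\Phi(f)$ lies in $L(A+E)$, and the factor $f-\xi_i\alpha$ is regular at $P_i$. Both conditions follow.

Conversely, the first condition gives $f\in L(A+E)$ and $J(f)=w$. At $P_i$, every factor $f-c\alpha$ has valuation at least $-e_i$. The difference of two factors has valuation exactly $-e_i$, so at most one factor has larger valuation.

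The second condition now forces some factor $f-\xi_i\alpha$ to be regular at $P_i$. Hence $f-\sum\xi_i\alpha_i\in L(A)=0$. Applying $J$ gives $w=\sum\xi_iw_i$. ∎

We next express both conditions using the single space $L(G_0)$. For $H\in\{H_1,H_2\}$, the divisor $G_0-H$ has degree at least $3g_Y$. We can find two nonzero sections $\psi,\psi'$ of it with no common zero, as follows.

Choose $\psi\ne0$ vanishing, as a section, to order at least $\deg(G_0-H)-g_Y$ at $O$. Its reduced zero divisor has degree at most $g_Y+1$. Subtracting that divisor from $G_0-H$ leaves degree at least $2g_Y-1$. So Riemann–Roch lets us prescribe nonzero values for $\psi'$ at all zeros of $\psi$.

Comparing valuations, a function $h$ lies in $L(H)$ exactly when $\psi h$ and $\psi'h$ both lie in $L(G_0)$. Let $\psi_1,\psi_2$ be such a pair for $H_1$, and $\psi_3,\psi_4$ such a pair for $H_2$. Put
$$(c_1,c_2,c_3,c_4)(T)=\big(\psi_1(T-\beta),\ \psi_2(T-\beta),\ \psi_3\Phi(T),\ \psi_4\Phi(T)\big).$$
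By Lemma 9,
$$\text{the instance is YES}\iff\text{some }f\in F(Y)\text{ has }c_1(f),\dots,c_4(f)\in L(G_0).\tag{6}$$
The coefficients of the polynomials $c_i$ are functions of degree $O(\gamma)$, and they are regular on $D_0$.

### The received word

Fix a basis $\omega_1,\dots,\omega_4$ of $K/F$. For each $P\in D_0$, label the $s^2$ points above $P$ arbitrarily as $(P,\tau)$, with $\tau\in F$. At $(P,\tau)$, place the symbol
$$\sum_{i=1}^4\omega_i\,c_i(\tau)(P).$$
The symbols in one fibre are distinct, since $\psi_1(P)$ and $\psi_2(P)$ are not both zero.

By (5), each codeword has the form $\sum\omega_if_i$ with $f_i\in L(G_0)$, and is constant on fibres. It therefore has at most one agreement in each fibre.

**YES instances.** Take $f$ as in (6). It lies in $L(A+E)$, so it is regular on $D_0$. The codeword $\sum\omega_ic_i(f)$ agrees with the received word at $(P,f(P))$ for every $P\in D_0$. The best agreement is thus $|D_0|=N/s^2$.

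**NO instances.** Take any codeword $\sum\omega_if_i$, and put $f=\beta+f_1/\psi_1$. By (6), some function $f_i-c_i(f)$ is nonzero. Its degree is $O(\gamma)$, because degree is subadditive under sums, products and quotients.

Suppose the codeword agrees with the received word at $(P,\tau)$, and $\psi_1(P)\ne0$. Comparing coefficients of $\omega_1$ gives $\tau=f(P)$. Comparing coefficients of $\omega_i$ then shows that $f_i-c_i(f)$ vanishes at $P$. The number of agreements is therefore at most
$$\deg\psi_1+\deg\big(f_i-c_i(f)\big)=O(\gamma)=O(N/s^3).$$
For sufficiently large $s$, this is less than $N/s^2$. ∎
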